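\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fC}{\mathfrak C}
\newcommand{\tA}{\widetilde{\mathcal A}}
\newcommand{\tB}{\widetilde{\mathcal B}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dom}{dom}

\begin{document}
\title{The atoms of operator-valued free sums in the general case}
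\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_1,\dots,X_n$ be free over a von Neumann algebra $\B$, and let $b\in\B$. We describe the kernel $p$ of $X_1+\dots+X_n-b$ with no trace and no hypothesis on the conditional expectation of $p$. When there is a trace, we calculate the trace of $p$ exactly. We deduce that free variables maximize the rank of every $*$-rational function, and that the strong Atiyah conjecture holds for all groups built from locally indicable groups by repeated amalgamated products and HNN extensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A$ be a von Neumann algebra with a faithful normal trace state $\tau$, let $\B\subset\A$ be a unital von Neumann subalgebra, and write $\rk(Y)$ for the trace of the range projection of $Y$. Fix $X_1,X_2\in\A$ and $b\in\B$, and let $p$ be the projection onto the kernel of $X_1+X_2-b$. Multiplication on either side by a projection $e$ lowers rank by at most $1-\tau(e)$, and therefore
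\begin{equation}\label{eq:intro}
\tau(p)\ge\tau(e)+\tau(f)-1-\rk(f(X_1-b_1)e)-\rk(f(X_2-b_2)e)
\end{equation}
for all projections $e,f\in\B$ and all decompositions $b=b_1+b_2$. For $e=f=1$ this reads $\tau(p)\ge\tau(p_1)+\tau(p_2)-1$, where $p_j=\ker(X_j-b_j)$. Bercovici and Voiculescu \cite{BV} showed that, for $\B=\C$, every atom of a sum of free selfadjoint variables is explained by this last inequality. Belinschi, Bercovici, and Liu \cite{BBL} extended the result to selfadjoint variables that are free over $\B$, provided that the conditional expectation $E(p)$ is \emph{invertible}. They obtain $b_1,b_2$ such that $p=p_1\wedge p_2$ and $\tau(p)=\tau(p_1)+\tau(p_2)-1$, and they handle the case in which $E(p)$ has closed range by compression. Without a trace, they show for bounded variables, again with $E(p)$ invertible, that $p_1$ and $p_2$ are nonzero.

We remove the hypothesis on $E(p)$ altogether. If $X_1$ and $X_2$ are free over $\B$, then \emph{equality always holds in \eqref{eq:intro} for some $e,f,b_1,b_2$}, where the $b_j$ are affiliated with $\B$ (Theorem \ref{thm:trace}). This gives a necessary and sufficient condition for $b$ to be an atom, together with the mass of the atom. The variables may be unbounded and need not be selfadjoint, and there may be any finite number of them.

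The trace can be removed as well (Theorem \ref{thm:notrace}). For selfadjoint variables, the relations $p=p_1\wedge p_2$ and $p_1\vee p_2=1$, which together amount to the conclusion of \cite{BBL} in the tracial case, hold in every $W^*$-probability space when the variables are bounded and $E(p)$ is merely injective. The theorem also covers unbounded variables and arbitrary $E(p)$. In this generality we obtain the structure of the kernel, but no formula for its size. Our proofs rest on one orthogonality relation for free projections (Lemma \ref{lem:key}). They use no subordination functions, and we do not extend the auxiliary identities of \cite{BBL} for the boundary derivatives of those functions.

There are two applications. Section \ref{sec:poly} shows that, among all ways of coupling given algebras over $\B$, the free one maximizes the rank of every polynomial and rational expression. For $\B=\C$ this proves a conjecture of Arizmendi, C\'ebron, Speicher, and Yin \cite[Section 1.1]{ACSY}. Section \ref{sec:groups} proves the strong Atiyah conjecture over $\C$ for a class of groups that contains the locally indicable groups and is closed under graphs of groups with arbitrary edge groups. Higman's group and the simple groups of Burger and Mozes \cite{BM} belong to this class.

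Atoms of polynomials in scalar-valued free variables were studied in \cite{SS,MSY,ACSY}. In \cite{ACSY}, maximality of the rank is proved for normal variables and expressions without adjoints, assuming only an inequality between the atomic parts of the marginals. Our formula resembles the formula of Fortin and Reutenauer \cite{FR} for noncommutative rank, and Aomoto's formula for eigenvalues of periodic operators on trees \cite{Ao,BGM}. The Atiyah conjecture was proved for locally indicable groups by Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL}, and S\'anchez-Peralta \cite{SP} showed that it passes to graphs of groups with finite edge groups. For arbitrary edge groups, Fisher and S\'anchez-Peralta \cite{FS} embed the group algebra in an abstractly constructed division ring. (An earlier preprint \cite{DS} on arbitrary edge groups was withdrawn.)

\section{Random variables and their kernels}

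Throughout, $\A$ is a von Neumann algebra on a Hilbert space $\HH$, $\B$ is a unital von Neumann subalgebra, and $E:\A\to\B$ is a faithful normal conditional expectation. We apply $E$ entrywise to matrices. A closed subspace of $\HH^k$ \emph{belongs to} a von Neumann algebra $\mathcal C$ if its projection is in $M_k(\mathcal C)$. Equivalently, it is invariant under the diagonal action of the unitaries of $\mathcal C'$. Given a projection $p\in\A$, we write $s(p)$ for the support projection of $E(p)$.

\begin{lem}\label{lem:hull}
The projection $s(p)$ is the smallest projection in $\B$ that majorizes $p$.
\end{lem}

\begin{proof}
Let $r\in\B$ be a projection. Since $E$ is faithful, $rp=0$ if and only if $rE(p)r=E(rpr)=0$, that is, if and only if $rs(p)=0$.
\end{proof}

We say that we are in the \emph{tracial case} if $\A$ has a faithful normal trace state $\tau$ such that $\tau\circ E=\tau$. The following facts are then standard; see \cite[Chapter 8]{Luck}. The closed, densely defined operators affiliated with $\A$ form a von Neumann regular $*$-algebra $\tA$. The map $v\mapsto v\tA^k$ is a lattice isomorphism from the projections in $M_k(\A)$ onto the finitely generated submodules of the right module $\tA^k$. It takes the graph of $X\in\tA$ to $\{(\xi,X\xi):\xi\in\tA\}$. We write $\dim v=\dim v\tA^k=\sum_i\tau(v_{ii})$, and this dimension is additive in short exact sequences. For a matrix $Y$ over $\tA$, $\ker(Y)$ denotes the kernel projection and $\rk(Y)$ the dimension of the range. Submodules that belong to $\B$ are stable under sums, intersections, and images by matrices over $\tB$.

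\begin{lem}\label{lem:easy}
In the tracial case, let $Y_1,\dots,Y_n\in\tA$ and let $e,f\in\A$ be projections. Then
\[
\tau(\ker(Y_1+\dots+Y_n))\ge\tau(e)+\tau(f)-1-\sum_{j=1}^n\rk(fY_je).
\]
\end{lem}

\begin{proof}
The sum $Y$ equals $Y(1-e)+(1-f)Ye+\sum_jfY_je$, and rank is subadditive.
\end{proof}

\section{Freeness and general position}\label{sec:main}

Let $n\ge2$, and let $\A_1,\dots,\A_n$ be von Neumann subalgebras of $\A$ that contain $\B$. We assume that they are \emph{free over $\B$} \cite{Voi}: the expectation $E$ vanishes on every product of elements of $\bigcup_j(\A_j\cap\ker E)$ in which neighboring factors come from algebras with different indices. Each $\A_j$ is then free from the von Neumann algebra generated by the others, and the algebras $M_k(\A_j)$ are free over $M_k(\B)$.

\begin{lem}\label{lem:key}
Let $p_1\in\A_1$ and $p_2\in\A_2$ be projections, and set $p=p_1\wedge p_2$ and $q=(1-p_1)\wedge(1-p_2)$. Then $E(q)E(p)=0$.
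\end{lem}

\begin{proof}
Fix a state $\varphi$ on $\B$. Let $\G$ be the GNS space of $(\A,\varphi\circ E)$, and write $\hat x\in\G$ for the class of $x\in\A$. Set $W_0=\B$. For $k\ge1$, let $W_k$ be the span of the products $a_k\cdots a_2a_1$ in which $E(a_i)=0$, $a_i\in\A_1$ for odd $i$, and $a_i\in\A_2$ for even $i$. Let $\Pi_k$ be the projection onto the closure of $\widehat{W_k}$ in $\G$. By freeness these projections are pairwise orthogonal, and $\Pi_0\hat x=\widehat{E(x)}$.

Put $j=1$ if $k$ is even and $j=2$ if $k$ is odd. Then $W_k+W_{k+1}$ is the span of $\A_jW_k$, so $\Pi_k+\Pi_{k+1}$ commutes with the action of $\A_j$. Since $p_j\hat p=\hat p$ and $p_j\hat q=0$, the numbers $\gamma_k=\langle\Pi_k\hat p,\hat q\rangle$ satisfy
\[
\gamma_k+\gamma_{k+1}=0,\quad k\ge0.
\]
On the other hand, $\sum_k|\gamma_k|\le\|\hat p\|\|\hat q\|<\infty$. Thus $0=\gamma_0=\varphi(E(q)E(p))$, and $\varphi$ was arbitrary.
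\end{proof}

It follows that free projections are in general position once they are cut down by the right projection of $\B$.

\begin{thm}\label{thm:proj}
Let $p_j\in\A_j$ be projections, and set $p=\bigwedge_jp_j$, $e=s(p)$, and $r_j=p_j\wedge e$. Then
\begin{equation}\label{eq:gp}
r_j\vee\bigwedge_{i\ne j}r_i=e,\quad j=1,\dots,n.
\end{equation}
In the tracial case,
\begin{equation}\label{eq:projmax}
\tau(p)=\max_w\Big[\sum_{j=1}^n\tau(p_j\wedge w)-(n-1)\tau(w)\Big],
\end{equation}
where $w$ ranges over the projections of $\B$. The maximum is attained at $w=e$.
\end{thm}

\begin{proof}
The projections $r_j$ and $r_j'=\bigwedge_{i\ne j}r_i$ are free over $\B$, and $r_j\wedge r_j'=p$ because $p\le e$. Lemma \ref{lem:key} gives $E(q)e=0$ for $q=1-r_j\vee r_j'$. Hence $E(eqe)=0$, so $qe=0$, and this proves \eqref{eq:gp}.

In the tracial case, \eqref{eq:gp} implies $r_j\vee(r_1\wedge\dots\wedge r_{j-1})=e$ for $j\ge2$. Repeated use of $\tau(r\wedge r')=\tau(r)+\tau(r')-\tau(r\vee r')$ yields $\tau(p)=\sum_j\tau(r_j)-(n-1)\tau(e)$. For arbitrary $w$, the same identity shows that the bracket in \eqref{eq:projmax} is at most $\tau(p\wedge w)$.
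\end{proof}

We now apply this result to graphs of operators.

\begin{thm}\label{thm:notrace}
Let $X_j$ be a selfadjoint operator affiliated with $\A_j$, $j=1,\dots,n$, and let $b=b^*\in\B$. Denote by $p$ the projection onto the closure of
\[
\K=\Big\{\xi\in\bigcap_j\dom X_j:\sum_jX_j\xi=b\xi\Big\},
\]
and set $e=s(p)$. There exist closed symmetric operators $b_1,\dots,b_n$ in $e\HH$, affiliated with $e\B e$, that have the following properties, where
\[
\K_j=\{\xi\in\dom X_j\cap\dom b_j:eX_j\xi=b_j\xi\}.
\]
\begin{enumerate}
\item[(i)] The space $\bigcap_j\dom b_j$ is dense in $e\HH$, and $\sum_jb_j=ebe$ on it.
\item[(ii)] $\K=\{\xi\in\bigcap_j\K_j:(1-e)(\sum_jX_j-b)\xi=0\}$. In particular, $\K=\bigcap_j\K_j$ if $E(p)$ is injective.
\item[(iii)] For each $j$, the space $\K_j+\bigcap_{i\ne j}\K_i$ is dense in $e\HH$.
\item[(iv)] Every closed operator affiliated with $e\B e$ that agrees with $eX_j$ on $\K$ is an extension of $b_j$.
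\item[(v)] If $\B$ is finite, each $b_j$ is selfadjoint. If all the $X_j$ are bounded, then $b_jE(p)=eE(X_jp)$; if in addition $E(p)$ has closed range, then $b_j=b_j^*\in e\B e$.
\end{enumerate}
\end{thm}

\begin{proof}
Write the elements of $\HH^{n+1}$ as $x=(\xi,\eta_1,\dots,\eta_n)$, and define
\[
Q=\Big\{x:\sum_j\eta_j=b\xi\Big\},\quad V_j=\{x\in Q:\xi\in\dom X_j,\ \eta_j=X_j\xi\},\quad V=\bigcap_jV_j.
\]
The space $Q$ belongs to $\B$, $V_j$ belongs to $\A_j$, and $V=\{(\xi,X_1\xi,\dots,X_n\xi):\xi\in\K\}$. Let $L$ be the smallest closed subspace that belongs to $\B$ and contains $V$. Then $L\subset Q$. By Lemma \ref{lem:hull} and Theorem \ref{thm:proj}, applied in $M_{n+1}(\A)$,
\begin{equation}\label{eq:dense}
(L\cap V_j)+\bigcap_{i\ne j}(L\cap V_i)\ \text{ is dense in }L.
\end{equation}

Consider the form $\Omega_j(x,x')=\langle\eta_j,\xi'\rangle-\langle\xi,\eta_j'\rangle$. It vanishes when both arguments are in $V_j$. It also vanishes when both are in $\bigcap_{i\ne j}V_i$, where $\eta_j=b\xi-\sum_{i\ne j}X_i\xi$. Since $V$ lies in each of these two spaces, \eqref{eq:dense} shows that $\Omega_j(V,L)=0$. The closed subspace $\{x:\Omega_j(x,L)=0\}$ belongs to $\B$ and contains $V$, so it contains $L$. Thus
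\begin{equation}\label{eq:iso}
\Omega_j(L,L)=0,\quad j=1,\dots,n.
\end{equation}

Let $\D$ be the set of first coordinates of the elements of $L$. We have $L\subset e\HH\oplus\HH^n$ by minimality, while the closure of $\D$ belongs to $\B$ and contains $\K$. So $\D$ is dense in $e\HH$. If $x\in L$ and $\xi=0$, then \eqref{eq:iso} gives $\eta_j\perp\D$, that is, $e\eta_j=0$. Therefore the rule $\xi\mapsto e\eta_j$, $x\in L$, defines an operator on $\D$. It is symmetric by \eqref{eq:iso}, and it commutes with the unitaries of $\B'$. We let $b_j$ be its closure.

For $\xi\in\bigcap_j\dom b_j$ and $\xi'\in\D$, the inclusion $L\subset Q$ yields
\[
\Big\langle\sum_jb_j\xi,\xi'\Big\rangle=\Big\langle\xi,\sum_jb_j\xi'\Big\rangle=\langle b\xi,\xi'\rangle,
\]
which proves (i). The first coordinates of the elements of $L\cap V_j$ lie in $\K_j$. Hence $\K\subset\K_j$, and (iii) follows from \eqref{eq:dense}. If $\xi\in\bigcap_j\K_j$, then $e(\sum_jX_j-b)\xi=0$ by (i), and (ii) follows. If $c$ is an operator as in (iv), the closed subspace $\{x:\xi\in\dom c,\ c\xi=e\eta_j\}$ belongs to $\B$ and contains $V$. It therefore contains $L$, so $c$ extends $b_j$.

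A densely defined closed symmetric operator affiliated with a finite von Neumann algebra is selfadjoint, which gives the first part of (v). Suppose that the $X_j$ are bounded, and let $\ell\in M_{n+1}(\B)$ be the projection onto $L$. The column $(p,X_1p,\dots,X_np)$ is annihilated by $1-\ell$, and hence so is its image under $E$. Thus $E(p)\HH\subset\D$ and $b_jE(p)=eE(X_jp)$. If $E(p)$ has closed range, then $\D=e\HH$, so $b_j$ is bounded.
\end{proof}

\begin{rem}
The operators $b_j$ can be unbounded even if $E(p)=1$. Take $b=0$ and $X_1=-X_2$ unbounded and affiliated with $\B$; then $b_1=X_1$. (So the $b_j$ of \cite[Theorem 3.5]{BBL} must also be allowed to be unbounded when the variables are.)

They can also fail to be selfadjoint. Let $(\mathcal M,\varphi)$ be the free product of two copies of $M_2(\C)$, each with a faithful state that gives $e_{11}$ the value $3/4$. The two copies $q_1,q_2$ of $e_{11}$ generate an algebra on which $\varphi$ is a trace, so $\varphi(q_1\wedge q_2)\ge1/2$. Let $\B$ consist of all bounded operators on $L^2(0,\infty)$, let $\A=\B\overline\otimes\mathcal M$, and let $E=\mathrm{id}\otimes\varphi$. Take $b=0$, and let $X_1$ and $-X_2$ be the two copies of $i\,d/dt$ on $L^2(\mathbb R)=L^2(0,\infty)\otimes\C^2$. On the range of $1\otimes(q_1\wedge q_2)$, both extend $S\otimes1$, where $S$ is the minimal operator $i\,d/dt$ on the half line. Thus $E(p)\ge1/2$ and $b_1$ extends $S\otimes1$. But $S$ has no selfadjoint extension.
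\end{rem}

In the tracial case, the space $L$ yields an exact formula.

\begin{thm}\label{thm:trace}
In the tracial case, let $X_j\in\tA_j$ and $b\in\tB$ be arbitrary, and set $p=\ker(X_1+\dots+X_n-b)$. Then
\begin{equation}\label{eq:main}
\tau(p)=\max\Big[\tau(e)+\tau(f)-1-\sum_{j=1}^n\rk(f(X_j-b_j)e)\Big],
\end{equation}
where $e,f\in\B$ are projections, $b_j\in\tB$, and $b_1+\dots+b_n=b$. The maximum is attained with $e=s(p)$. If $b$ and the $X_j$ are selfadjoint, it is attained with $e=s(p)\le f$ and with selfadjoint $b_j$.
\end{thm}

\begin{proof}
Lemma \ref{lem:easy} shows that no value of the bracket exceeds $\tau(p)$. For the converse, we replace $X_1$ by $X_1-b$ and so assume that $b=0$. Define submodules $Q,V_j,V,L$ of $\tA^{n+1}$ by the formulas of the preceding proof. Then $\dim V=\tau(p)$, and Theorem \ref{thm:proj} gives
\begin{equation}\label{eq:count}
\tau(p)=\dim L-\sum_{j=1}^n\big(\dim L-\dim(L\cap V_j)\big).
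\end{equation}

As before, the first coordinates of the elements of $L$ form the module $e\tA$, where $e=s(p)$. Since $L$ belongs to $\B$ and $\tB$ is regular, $L$ contains an element $x_0=(e,c_1,\dots,c_n)$ with $c_j=c_je\in\tB$. We have $\sum_jc_j=0$ because $L\subset Q$. Set $N=\{x\in L:\xi=0\}$, so that $L=x_0\tA\oplus N$ and
\[
\dim L=\tau(e)+\dim N.
\]
Let $N_j$ be the set of coordinates $\eta_j$ of the elements of $N$, and define the projection $f\in\B$ by $\sum_jN_j=(1-f)\tA$. The module $N$ lies in the kernel of the summation map from $\bigoplus_jN_j$ onto $(1-f)\tA$. Hence
\[
\dim N\le\sum_j\dim N_j+\tau(f)-1.
\]
The map $x\mapsto\eta_j-X_j\xi$ on $L$ has kernel $L\cap V_j$ and range $(X_j-c_j)e\tA+N_j$. Left multiplication by $f$ annihilates $N_j$, and so
\[
\dim L-\dim(L\cap V_j)\ge\dim N_j+\rk(f(X_j-c_j)e).
\]
Substituting the last three relations in \eqref{eq:count}, we see that $\tau(p)$ is at most the value of the bracket at $e$, $f$, and $b_j=c_j$. This proves \eqref{eq:main}.

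Suppose that the $X_j$ are selfadjoint. Then \eqref{eq:iso} applies, and it says that $\xi^*\eta_j'=\eta_j^*\xi'$ for all $x,x'\in L$. Taking $x=x_0$ and $x'\in N$ gives $eN_j=0$, so $e\le f$. Taking $x=x'=x_0$ shows that $ec_j$ is selfadjoint. The elements $b_j=c_j+c_j^*-ec_j$ are therefore selfadjoint. Their sum is zero and $b_je=c_j$, so they can replace the $c_j$.
\end{proof}

\begin{cor}\label{cor:inj}
With the notation of Theorem \ref{thm:trace}, suppose that $b$ and the $X_j$ are selfadjoint and that $E(p)$ is injective. There are unique $b_1,\dots,b_n\in\tB$ such that $p\le p_j=\ker(X_j-b_j)$ for all $j$. They are selfadjoint, their sum is $b$, and
\[
p=\bigwedge_jp_j,\qquad\tau(p)=\sum_j\tau(p_j)-(n-1).
\]
\end{cor}

\begin{proof}
We have $e=f=1$ in the last assertion of Theorem \ref{thm:trace}, and this gives the formula for $\tau(p)$. It follows that $\tau(p)\le\tau(\bigwedge_jp_j)$. Since $\bigwedge_jp_j\le p$, these projections are equal. If also $X_jp=b_j'p$ with $b_j'\in\tB$, then $\ker(b_j-b_j')\ge s(p)=1$.
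\end{proof}

\begin{rem}
The projections $e$ and $f$ cannot be omitted from \eqref{eq:main}. Let $x,y$ be free selfadjoint variables without eigenvalues, and take $\B=M_3(\C)$, $b=0$, $X_1=(e_{13}+e_{31})\otimes x$, and $X_2=(e_{23}+e_{32})\otimes y$. The kernel of $X_1+X_2$ is generated by $(1,-y^{-1}x,0)$. It has trace $1/3$, and the maximum is attained at $e=f=e_{11}+e_{22}$ and $b_j=0$. If it were attained with $e=f=1$, we would have $X_1p=b_1p$ as in the preceding proof. This gives $(1+\beta y^{-1})x=\alpha$ for some scalars $\alpha,\beta$, which is impossible.
\end{rem}

\section{Polynomials and rational functions}\label{sec:poly}

We recall the linearization trick of Higman \cite{Hig}.

\begin{lem}\label{lem:lin}
Let $R$ be a ring generated by unital subrings $R_1,\dots,R_n$, and let $T$ be a square matrix over $R$. For some $m$, there are matrices $T_j$ over $R_j$ and invertible matrices $U,U'$ over $R$ such that $T\oplus1_m=U(T_1+\dots+T_n)U'$.
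\end{lem}

\begin{proof}
Write the entries of $T$ as sums of products of elements of $\bigcup_jR_j$. Split these products, one at a time, by means of the block identity
\[
\begin{bmatrix}x+yz&0\\0&1\end{bmatrix}=\begin{bmatrix}1&y\\0&1\end{bmatrix}\begin{bmatrix}x&-y\\z&1\end{bmatrix}\begin{bmatrix}1&0\\-z&1\end{bmatrix}.\qedhere
\]
\end{proof}

A rational expression is \emph{defined} at a tuple of elements of $\tA$ if every inverse that occurs in it exists in $\tA$. Trace-preserving unital $*$-homomorphisms extend to affiliated operators, and the extensions preserve rank.

\begin{thm}\label{thm:univ}
In the tracial case, let $\A_1,\dots,\A_n$ be free over $\B$. Let $\mathcal M$ be a von Neumann algebra with a faithful normal trace state, and let $\pi_j:\A_j\to\mathcal M$ be trace-preserving unital $*$-homomorphisms that agree on $\B$. Let $x=(x_1,\dots,x_d)$ with $x_k\in\tA_{j(k)}$, and set $y_k=\pi_{j(k)}(x_k)$.
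\begin{enumerate}
\item[(i)] For every matrix $P$ of noncommutative polynomials, $\rk P(y)\le\rk P(x)$.
\item[(ii)] Every rational expression $R$ that is defined at $y$ is defined at $x$, and $\rk R(y)\le\rk R(x)$.
\end{enumerate}
\end{thm}

\begin{proof}
Adding zero rows or columns, we may suppose that $P$ is square. By Lemma \ref{lem:lin}, applied in the free algebra, we may further suppose that $P=\sum_jT_j$, where $T_j$ is $m\times m$ and involves only the variables with $j(k)=j$. Apply Theorem \ref{thm:trace} in $M_m(\A)$ to $X_j=T_j(x)$ and $b=0$, and choose $e,f,b_j$ that attain the maximum. Their images in $M_m(\widetilde{\mathcal M})$ are the same under all the $\pi_j$, and $\pi_j$ preserves the rank of $f(X_j-b_j)e$. Lemma \ref{lem:easy}, applied in $M_m(\mathcal M)$, now gives $\dim\ker P(y)\ge\dim\ker P(x)$. This proves (i).

Every rational expression $R$ has a linear representation \cite{HMS}: there are a scalar row $u$, a scalar column $v$, and a polynomial matrix $A$ of some size $m\times m$ such that, wherever $R$ is defined, $A$ is invertible and $R=uA^{-1}v$. At such points,
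\[
\rk\begin{bmatrix}0&u\\v&A\end{bmatrix}=m+\rk R.
\]
Thus (i) gives $\rk R(y)\le\rk R(x)$ whenever both sides are defined. An affiliated operator is invertible exactly when its rank is $1$. So induction on the length of $R$ shows that $R$ is defined at $x$ if it is defined at $y$.
\end{proof}

Taking $\B=\C$ and letting $\A_j$ be generated by $X_j$, we obtain the statement conjectured in \cite{ACSY}. The variables need not be normal.

\begin{cor}
Let $X=(X_1,\dots,X_n)$ and $Y=(Y_1,\dots,Y_n)$ be tuples in tracial $W^*$-probability spaces. Suppose that the $X_j$ are $*$-free and that $X_j$ has the same $*$-distribution as $Y_j$ for each $j$. If a rational expression $R$ is defined at $(Y,Y^*)$, then it is defined at $(X,X^*)$, and $\rk R(Y,Y^*)\le\rk R(X,X^*)$.
\end{cor}

\section{Matrices over group algebras}\label{sec:groups}

All groups in this section are countable. We write $\N(G)$ for the von Neumann algebra of $G$, $\U(G)$ for the algebra of affiliated operators, and $\D(G)$ for the division closure of $\C G$ in $\U(G)$. Inclusions of groups induce rank-preserving inclusions of these algebras, and $\U(H)\cap\U(H')=\U(H\cap H')$.

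For torsion-free $G$, the \emph{strong Atiyah conjecture} over $\C$ asserts that every matrix over $\C G$ has integer rank. This holds if and only if $\D(G)$ is a division ring \cite{Lin}, \cite[Lemma 10.39]{Luck}. In that case, $\rk$ agrees with the linear algebra rank on matrices over $\D(G)$. A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$. This property is preserved by extensions and free products, and it implies that $\D(G)$ is a division ring \cite{JL}.

If $G=G_1*_HG_2$, then $\N(G_1)$ and $\N(G_2)$ are free over $\N(H)$. So \eqref{eq:projmax} expresses ranks over $\C G$ in terms of a projection $w$ over $\N(H)$. Our task is to replace $w$ by a projection over $\D(H)$. To this end, we say that $G$ has \emph{property} (P) if $\D(G)$ is a division ring and
\[
\D(G)\cap\U(H)=\D(H)\quad\text{for every subgroup }H\subset G.
\]
This property passes to subgroups and to directed unions.

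Given $H\subset G$, we use the group
\begin{equation}\label{eq:hat}
\hat G=G*_H(H\times\langle a\rangle)=F\rtimes G,
\end{equation}
where $a$ has infinite order and $F$ is free on the elements $gag^{-1}$, $gH\in G/H$. \emph{An element of $\U(G)$ commutes with $a$ if and only if it lies in $\U(H)$.} For bounded elements this follows by comparing Fourier coefficients, because $aga^{-1}\notin G$ for $g\in G\setminus H$. The general case follows from the polar decomposition and the spectral theorem.

We also use Laurent expansions. Let $L$ be locally indicable, let $\chi:L\to\Z$ be a surjective homomorphism with kernel $N$, and let $\chi(t)=1$. The sum $S=\sum_i\D(N)t^i$ is direct, as one sees by applying the automorphisms $g\mapsto z^{\chi(g)}g$, $|z|=1$. Thus $S$ is a skew Laurent polynomial ring, and $\D(L)$ is its Ore field of fractions. In particular, $\D(L)$ embeds in the skew Laurent series field $\D(N)((t))$. We write $x=\sum_{i\ge i_0}x_i$, with \emph{terms} $x_i\in\D(N)t^i$, and we call $x$ \emph{homogeneous} if at most one term is nonzero.

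The next lemma is a version of the induction on complexity due to Hughes \cite{Hu}, developed in \cite{DHS} and used in \cite{JL}. We include a proof of the form that we need.

\begin{lem}\label{lem:complexity}
Let $G$ be locally indicable. There is an ordinal valued function $c$ on $\D(G)$, invariant under multiplication by elements of $G$, with the following property. If $x\in\D(G)$ is not a scalar multiple of a group element, there are $g\in G$, a subgroup $L$, and a surjection $\chi:L\to\Z$ such that $y=xg^{-1}\in\D(L)$ and $c(y_i)<c(x)$ for all $i$.
\end{lem}

\begin{proof}
Sums and products of ordinals are the natural (Hessenberg) ones. They are commutative, associative, distributive, and strictly increasing on nonzero ordinals. Set $\theta(\alpha)=\omega^{\omega^\alpha}\ge\alpha$. The ordinals less than $\theta(\alpha)$ are closed under both operations.

A \emph{formula} is built from nonzero scalars by the operations $Z+Z'g$ (with $g\in G$), $ZZ'$, and $Z^{-1}$, in such a way that every subformula has a nonzero value in $\D(G)$. The values of $Y,Z,Z'$ are denoted $y,z,z'$. Scalars have weight $1$, and the three operations produce the weights $|Z|+|Z'|$, $|Z||Z'|$, and $\theta(|Z|)$, respectively. Set $c(0)=0$, and for $x\neq0$ let $c(x)$ be the least weight of a formula with value in $xG$. Conjugating all the group elements in a formula conjugates its value and preserves its weight. It follows that $c$ is defined on a division ring containing $\C G$, hence on $\D(G)$, that $c(gxh)=c(x)$ for $g,h\in G$, and that
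\begin{equation}\label{eq:c}
c(x+x')\le c(x)+c(x'),\quad c(xx')\le c(x)c(x'),\quad c(x^{-1})\le\theta(c(x)).
\end{equation}

Suppose that the group elements in a formula $Y$ lie in $L$, and let $\chi:L\to\Z$ be a surjection with kernel $N$. We claim that
\begin{equation}\label{eq:terms}
\sum_{i\in I}c(y_i)\le|Y|\quad\text{for every finite }I\subset\Z.
\end{equation}
Note that \eqref{eq:terms} forces $c(y_i)<|Y|$ for all $i$ if $y$ is not homogeneous. We argue by induction on $Y$. Scalars are trivial, and sums and products follow from \eqref{eq:c} and distributivity. Let $Y=Z^{-1}$. If $z$ is homogeneous, so is $y$, and \eqref{eq:c} applies. Otherwise $c(z_i)<|Z|$ for all $i$. Each $y_i$ is a finite sum of products of the elements $\pm z_k$ and of the inverse of the lowest term of $z$. The value of $c$ at each of these factors is less than $\theta(|Z|)=|Y|$, and \eqref{eq:terms} follows.

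Call $Y$ \emph{minimal} if $|Y|=c(y)$. By \eqref{eq:c}, subformulas of minimal formulas are minimal. We claim that \emph{if $Y$ is minimal and $y$ is homogeneous, then all the group elements in $Y$ lie in $N$}, so that $y$ has degree zero. Again we use induction, scalars and inverses being immediate. If $Y=ZZ'$, then $y=z_iz'_k$ is the product of the lowest terms. Minimality forces $c(z_i)=|Z|$ and $c(z'_k)=|Z'|$, so $z$ and $z'$ are homogeneous and the induction applies. If $Y=Z+Z'g$ and $y$ has degree $i$, then $y=z_i+z'_{i-\chi(g)}g$. In the same way, $z=z_i$ and $z'=z'_{i-\chi(g)}$. Both have degree zero by induction, so $\chi(g)=0$. This proves the claim.

Given $x$ as in the statement, choose a minimal formula $Y$ with value $y=xg^{-1}$. Its group elements generate a nontrivial finitely generated group $L$, which has a surjection $\chi$ onto $\Z$. By the second claim $y$ is not homogeneous, and so $c(y_i)<|Y|=c(x)$ for all $i$.
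\end{proof}

\begin{prop}\label{prop:LI}
Locally indicable groups have property \emph{(P)}.
\end{prop}

\begin{proof}
Let $H\subset G$ and $x\in\D(G)\cap\U(H)$. We show that $x\in\D(H)$ by induction on $c(x)$. This is clear for scalar multiples of group elements. Otherwise, write $x=yg$ as in Lemma \ref{lem:complexity}. The nonzero bounded operator
\[
x(1+x^*x)^{-1}=y(1+y^*y)^{-1}g
\]
lies in $\N(H)\cap\N(L)g$, so there exists $h\in H\cap Lg$. Replacing $x$ by $xh^{-1}$, we may assume that $x\in\D(L)$ and that its terms satisfy $c(x_i)<c(x)$.

Extend $\chi$ to the locally indicable group $F\rtimes L\subset\hat G$ by setting $\chi(F)=0$. The element $a$ has degree zero and commutes with $x$, so it commutes with every $x_i$. Thus $x_i\in\U(H)$, and $x_i\in\D(H)$ by induction.

Consider the graded subring $S_H=\bigoplus_i(\D(N)t^i\cap\D(H))$ of $S$. Its nonzero homogeneous elements are invertible in it, so $S$ has a basis $\{u_r\}$ of homogeneous elements as a right $S_H$-module. Choose $0\ne q\in S$ with $qx\in S$, and write $q=\sum_ru_rq_r$ with $q_r\in S_H$. The terms of $q_rx$ lie in $S_H$, and
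\[
\sum_ru_r(q_rx)_{i-\deg u_r}=(qx)_i=0
\]
for large $i$. Hence each $q_rx$ has only finitely many nonzero terms, so $q_rx\in S_H$. Since some $q_r$ is nonzero, $x\in\D(H)$.
\end{proof}

Let $\fC$ be the class of groups $G$ such that every group admitting a homomorphism to $G$ with locally indicable kernel has property (P). By Proposition \ref{prop:LI}, $\fC$ contains the locally indicable groups. It is closed under subgroups, directed unions, and extensions with locally indicable kernel. In particular, $G\in\fC$ implies $\hat G\in\fC$.

When $\D(G)$ is a division ring, we call a projection in $M_m(\N(G))$ \emph{rational over $G$} if its entries are in $\D(G)$. A matrix $A$ over $\D(G)$ with independent columns has range projection $A(A^*A)^{-1}A^*$, and $\D(G)$ is closed under adjoints. Therefore range projections of matrices over $\D(G)$ are rational, rational projections form a sublattice, and their dimensions are integers. The next proof adapts the usual construction of a Harder--Narasimhan filtration.

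\begin{lem}\label{lem:round}
Let $H\in\fC$ and let $w\in M_m(\N(H))$ be a projection. There is a step function $s\mapsto f_s$ on $(0,1)$, whose values are projections rational over $H$, such that
\[
\dim w=\int_0^1\dim f_s\,ds\quad\text{and}\quad\dim(w\wedge v)\le\int_0^1\dim(f_s\wedge v)\,ds
\]
whenever $H\subset G\in\fC$ and $v\in M_m(\N(G))$ is rational over $G$.
\end{lem}

\begin{proof}
Set $\sigma_s(v)=\dim(w\wedge v)-s\dim v$. Since $w\wedge(v\vee v')\ge(w\wedge v)\vee(w\wedge v')$, we have
\begin{equation}\label{eq:super}
\sigma_s(v\wedge v')+\sigma_s(v\vee v')\ge\sigma_s(v)+\sigma_s(v').
\end{equation}
For $k=0,\dots,m$, let $\mu_k$ be the supremum of $\dim(w\wedge v)$ over \emph{all} groups $G\in\fC$ containing $H$ and all $v$ rational over $G$ with $\dim v=k$. Set $\Phi(s)=\max_k(\mu_k-sk)$. With finitely many exceptions, each $s\in(0,1)$ has a single maximizing index $k$. Fix such an $s$, and choose $\varepsilon>0$ such that $\mu_l-sl\le\Phi(s)-2\varepsilon$ for $l\ne k$. Call a rational projection $v$ \emph{good} if $\sigma_s(v)>\Phi(s)-\varepsilon$.

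If $v$ and $v'$ are good and rational over the same group, \eqref{eq:super} gives $\sigma_s(v\wedge v')>\Phi(s)-2\varepsilon$. Then $v$, $v'$, and $v\wedge v'$ all have dimension $k$, so $v=v'$. Now let $v$ be good and rational over $G$. Since $a$ commutes with $w$, the projections $v$ and $ava^{-1}$ are both good and rational over $\hat G\in\fC$. They are therefore equal, and the entries of $v$ lie in $\D(G)\cap\U(H)=\D(H)$.

Thus all good projections are rational over $H$, and so there is only one. Call it $f_s$. It satisfies $\sigma_s(f_s)=\Phi(s)$, and it depends only on $k$. We have $\Phi'(s)=-\dim f_s$, $\Phi(0)=\dim w$, and $\Phi(1)=0$, and this proves the first formula.

Fix $G$ and $v$, and let $\Phi_v(s)$ be the supremum of $\sigma_s(v')$ over the projections $v'\le v$ rational over $G$. This is again a maximum of finitely many affine functions, one for each value of $\dim v'$, and $\Phi_v(0)=\dim(w\wedge v)$, $\Phi_v(1)=0$. By \eqref{eq:super} and the maximality of $f_s$, we have $\sigma_s(v'\wedge f_s)\ge\sigma_s(v')$. So the supremum can be restricted to $v'\le f_s\wedge v$. Hence $-\Phi_v'(s)\le\dim(f_s\wedge v)$ for all but finitely many $s$, and integration gives the second formula.
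\end{proof}

We need two results of Cohn \cite[Chapters 4 and 5]{Cohn}.
\begin{enumerate}
\item[(a)] If two division rings are generated by homomorphic images of a ring $R$, and they give the same rank to every matrix over $R$, then they are isomorphic over $R$.
\item[(b)] Let $R=D_1*_KD_2$ be the ring coproduct of two division rings over a common division subring. If $\{1\}\sqcup B_j$ is a right $K$-basis of $D_j$, the alternating words in $B_1$ and $B_2$ form a right $K$-basis of $R$. Moreover, $R$ embeds in its universal field of fractions, over which every matrix has rank at least as large as under any other homomorphism of $R$ to a division ring.
\end{enumerate}

\begin{prop}\label{prop:amalgam}
Let $G=G_1*_HG_2$ with $G_1,G_2\in\fC$, and let $T$ be a matrix over $\C G$.
\begin{enumerate}
\item[(i)] The rank of $T$ is an integer.
\item[(ii)] Let $\phi$ be a unital homomorphism from $\C G$ to a division ring $\F$ that preserves the ranks of matrices over $\C G_1$ and over $\C G_2$. Then $\rk_\F\phi(T)\le\rk T$.
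\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:lin}, we may assume that $T=T_1-T_2$ with $T_j\in M_m(\C G_j)$. The graph projection $v_j$ of $T_j$ is rational over $G_j$, and $\dim\ker T=\dim(v_1\wedge v_2)$. For projections $w\in M_{2m}(\N(H))$, set
\[
\psi(w)=\dim(v_1\wedge w)+\dim(v_2\wedge w)-\dim w.
\]
By Theorem \ref{thm:proj}, the maximum of $\psi$ is $\dim\ker T$. Let $w$ attain it. Lemma \ref{lem:round} gives $\psi(w)\le\int_0^1\psi(f_s)\,ds$. So the maximum is also attained at a projection $f$ that is rational over $H$. Since $\psi(f)$ is an integer, (i) follows.

In the situation of (ii), fact (a) shows that $\phi$ extends to embeddings $\phi_j:\D(G_j)\to\F$, and these agree on $\D(H)$. The columns of $\phi_j(v_j\wedge f)$ span a subspace of $\F^{2m}$ of dimension $\dim(v_j\wedge f)$. This subspace lies in the graph of $\phi(T_j)$. It also lies in the column space of $\phi_1(f)=\phi_2(f)$, which has dimension $\dim f$. The two graphs therefore intersect in dimension at least $\psi(f)=\dim\ker T$, and (ii) follows.
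\end{proof}

\begin{thm}\label{thm:atiyah}
The fundamental group of a graph of groups with vertex groups in $\fC$, and with arbitrary edge groups, belongs to $\fC$. In particular, it satisfies the strong Atiyah conjecture over $\C$.
\end{thm}

\begin{proof}
We first show that $G=G_1*_CG_2$ has property (P) if $G_1,G_2\in\fC$. Fix $H\subset G$ and form $\hat G$ as in \eqref{eq:hat}. It is the amalgam, over $F\rtimes C$, of the groups $F\rtimes G_j\in\fC$. By Proposition \ref{prop:amalgam}(i), $\D(\hat G)$ is a division ring, and so is $\D(\Lambda)$ for every subgroup $\Lambda\subset\hat G$. Set
\[
R=\D(G)*_{\D(H)}\D(H\times\langle a\rangle),
\]
let $\F$ be the universal field of fractions of $R$, and let $\phi:\C\hat G\to R\subset\F$ be the natural map. The inclusion $\C\hat G\subset\D(\hat G)$ factors through $R$. By (b), $\rk_\F\phi(T)\ge\rk T$ for every matrix $T$ over $\C\hat G$.

Call a subgroup $\Lambda\subset\hat G$ \emph{tame} if equality holds for all matrices over $\C\Lambda$. The groups $G$ and $H\times\langle a\rangle$ are tame. So are conjugates, subgroups, and directed unions of tame groups. By Proposition \ref{prop:amalgam}(ii), a subgroup that is an amalgam of two tame groups from $\fC$ is tame.

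Fix $j$, and list the orbits $O_1,O_2,\dots$ of $G_j$ on $G/H$. Let $\Lambda_k$ be generated by $G_j$ and the free generators of $F$ indexed by $O_1\cup\dots\cup O_k$, so that $\Lambda_0=G_j$. If $gH\in O_k$ and $H_k=G_j\cap gHg^{-1}$, then
\[
\Lambda_k=\Lambda_{k-1}*_{H_k}(H_k\times\langle gag^{-1}\rangle).
\]
The second factor lies in a conjugate of $H\times\langle a\rangle$, and both factors lie in $F\rtimes G_j\in\fC$. By induction every $\Lambda_k$ is tame, and so is their union $F\rtimes G_j$. Consequently $\hat G$ is tame.

By (a), $\phi$ extends to an embedding $\D(\hat G)\to\F$. On $\D(G)$ this embedding must agree with the inclusion $\D(G)\subset R$. If $x\in\D(G)\cap\U(H)$, then $xa=ax$ in $\D(\hat G)$, and hence in $R$. If $x$ were not in $\D(H)$, we could take $x\in B_1$ and $a\in B_2$ in (b), and then $xa$ and $ax$ would be distinct basis elements. Thus $G$ has property (P).

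Next, let $\Gamma\to G$ have locally indicable kernel. By the Kurosh subgroup theorem, the kernel of the induced surjection $\Gamma*G\to G$ is locally indicable as well. The group $\Gamma*G$ is the amalgam of the preimages of $G_1$ and $G_2$, which belong to $\fC$. So $\Gamma*G$ has property (P), and so does $\Gamma$. This proves that $\fC$ is closed under amalgamated products.

Finally, let $A\in\fC$, and let $\alpha:K\to K'$ be an isomorphism between subgroups of $A$. Following Higman, Neumann, and Neumann, amalgamate $A*\langle u\rangle$ with $A*\langle v\rangle$ by identifying $A*uKu^{-1}$ with $A*vK'v^{-1}$ via $\alpha$. The resulting group is in $\fC$. It is the free product of $\langle v\rangle$ with the HNN extension of $A$ along $\alpha$, whose stable letter is $v^{-1}u$. So $\fC$ is closed under HNN extensions. Induction on the number of edges now covers finite graphs, and directed unions cover infinite ones.
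\end{proof}

\begin{cor}
The strong Atiyah conjecture over $\C$ holds for Higman's group $\langle a_i,\ i\in\Z/4\mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2\rangle$. It also holds for every group that acts freely on a finite product of trees, preserving the factors, and in particular for the simple groups of \emph{\cite{BM}}.
\end{cor}

\begin{proof}
Higman's group is obtained from cyclic groups by HNN extensions and amalgamated products. For a free action on a product of trees, the stabilizer of a point of the first tree acts freely on the product of the others. After subdividing the edges, Theorem \ref{thm:atiyah} applies by induction on the number of factors.
\end{proof}

We do not know whether every torsion-free group that satisfies the strong Atiyah conjecture belongs to $\fC$. Thus we do not prove that the conjecture passes to amalgams of arbitrary torsion-free groups that satisfy it.

\end{document}
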